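# Snapshots without the Scanner Lock

Claude

*Autonomous unpublished manuscript*

**Abstract.** With one scanner at a time, an atomic snapshot for $n$ processes can be built from read/write registers with $O(1)$ steps per update and $O(n)$ steps per scan. Compare-and-swap gives the same optimal bounds with concurrent scanners. For concurrent scanners and registers alone, the best known deterministic worst-case bound has been $O(n)$ for both operations, and no lower bound has excluded the optimal pair.

We show that the optimal pair is unattainable. If updates take $U\le\sqrt{\log n}$ steps, then scans need $\Omega(n^{1+1/U}/(U2^U))$ steps, regardless of the number and size of the registers, and even if swap is available. We also give two deterministic wait-free algorithms from registers. The first has constant-time updates and $O(n^{1+\varepsilon})$-step scans, for any fixed $\varepsilon>0$. The second has $O(\log n)$-step updates and $O(n)$-step scans. These bounds hold for every operation in executions of unbounded length.

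## 1 Introduction

A snapshot object [1, 2] has one component for each of $n$ processes. A process can `update` its own component or `scan` all of them, and the operations must be linearizable [18]. We write $U$ and $S$ for the worst-case number of shared-memory steps of an update and of a scan.

Delbianco, Sergey, Nanevski and Banerjee [12] verify the two-component case of an algorithm of Jayanti [21] that has $U=O(1)$ and $S=O(n)$. Their proof explains how updates can be so cheap: the scanner decides their logical order, sometimes after they have returned. The algorithm needs only reads and writes, but it assumes a lock that admits one scanner at a time. Jayanti removes this assumption using LL/SC or compare-and-swap.

We ask what it costs to remove the lock using reads and writes. The benchmark is the 1994 algorithm of Inoue, Masuzawa, Chen and Tokura [19], with $U,S=O(n)$. Its scan is asymptotically optimal [22]. Sublinear updates have been obtained by limiting the number of operations [5], by randomization [6], or by amortization [10]. The known linear lower bounds for updates restrict the number of registers or who may write to them [8, 20]. For general implementations with linear scans, the cost of an update could thus lie anywhere between constant and linear.

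### Our contributions

Our main result is a trade-off that makes no assumption about space or about the structure of the algorithm.

**Theorem 1.** Consider a deterministic linearizable snapshot implementation from registers supporting read and swap, whose components can take at least two values. Let $M=2^{-U}\lfloor (n-1)/(U+1)\rfloor$. Then
$$S\ \ge\ \lfloor M/6\rfloor\cdot\big(\lfloor (M/2)^{1/U}\rfloor-3U\big).$$
In particular, $S=\Omega\big(n^{1+1/U}/(U2^U)\big)$ whenever $U\le\sqrt{\log n}$.

Constant-time updates therefore force polynomially superlinear scans. Scans with $n\cdot\mathrm{polylog}\,n$ steps force $U\ge(1-o(1))\sqrt{\log n}$. We give an algorithm for each end of this trade-off.

**Theorem 2.** For every $\varepsilon\in(0,1]$ there is a deterministic wait-free linearizable snapshot from read/write registers with $U=O(1/\varepsilon^2)$ and $S=O_\varepsilon(n^{1+\varepsilon})$.

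**Theorem 3.** There is a deterministic wait-free linearizable snapshot from read/write registers with $U=O(\log n)$ and $S=O(n)$.

By Theorems 1 and 2, constant-time updates are compatible with $O(n^\alpha)$-step scans **if and only if $\alpha>1$**. Theorem 3 improves the update time of [19] exponentially and keeps its optimal scan time.

## 2 The challenge and main ideas

Suppose a scanner writes a fresh name into a register $X$. Each update reads $X$, then appends its value and that name to its own log. If $X$ stays unchanged while the scanner reads the logs, the scanner obtains a consistent view by dropping the updates that carry its name.

The trouble comes from other scanners. One that stalled long ago can overwrite $X$, after which new updates look old. Nearly $n$ such writes may be pending, and restarting after each costs $\Theta(n^2)$ steps in total.

**Hiding updates.** Updates could announce themselves, but the announcements can be hidden as well. Suppose that three updates $A,B,A'$ each write a common register and a private one, and that their order does not affect what they write. Let $\sigma$ be a sequence of scanner steps that misses the private register of $B$. The scanner cannot distinguish
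$$A\ \ \sigma\ \ B\ \ A' \qquad\text{from}\qquad B\ \ A\ \ \sigma\ \ A'.$$
If it must report $A$, the second execution forces it to report $B$. So it cannot return during $\sigma$ in the first execution, where $B$ has not begun. Section 4 shows that every implementation can be driven to a configuration with many such order-insensitive updates, and then chains this argument.

**Recovering cheaply.** Our algorithms reduce the cost of a restart. Scanners work in common *rounds*. An update that cannot find the current round reports itself through a tree. An update that does find the round uses registers private to it, which writes from earlier rounds cannot reach. In those registers, scanners build a *fence* that separates earlier updates from later ones. Sections 5 and 6 give the common algorithm, and Section 7 gives two fences.

## 3 Specification

**The model.** There are $n\ge2$ deterministic asynchronous processes, each of which may invoke either operation. A *step* is one access to an atomic multi-writer register. The algorithms use reads and writes. The lower bound also allows *swap*, which writes a value and returns the old one, and it treats a write as a swap whose response is ignored. Local computation is free, and logarithms are binary.

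Sequentially, a scan returns the last value written to each component, or its initial value if there is none. An execution is *linearizable* if its completed operations, together with some pending ones, can be put in a legal sequence that respects the order of non-overlapping operations.

**Known constructions.** We use two deterministic wait-free linearizable snapshots from read/write registers.

- **(K1)** One with $O(n)$ steps per operation [19].
- **(K2)** One with $O(\log^2 L\cdot\log n)$ steps per operation, provided there are at most $L$ updates [5].

## 4 The lower bound

Fix an implementation with step bounds $U$ and $S$. A process is *idle* if it has no pending operation. It *covers* a register if its next step is a swap on that register.

**Definition 4 (Trap).** A *trap* in a configuration is a pair $(u,Q)$, where $u$ is idle and $Q$ is a set of other processes covering distinct registers. To *fire* the trap, let each member of $Q$ take one step. Then let $u$, running alone, perform a complete update with a fixed value different from its component's current value. We require this update to access every register covered by $Q$.

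Let $R_1,\dots,R_a$, where $a\le U$, be the registers this update accesses, in order of first access. Those not covered by $Q$ are *exposed*. The *rank* of the trap is
$$\sum_{i:\ Q\text{ covers }R_i}2^{U-i}\ \in\ \{0,\dots,2^U-1\}.$$

A trap involves at most $U+1$ processes. As long as they take no steps and no exposed register is swapped, it remains a trap, and firing it produces the same update and writes the same values.

**Lemma 5 (Promotion).** If a process $q$ outside a trap $(u,Q)$ covers one of its exposed registers, there is a trap $(u,Q')$ of higher rank with $Q'\subseteq Q\cup\{q\}$.

*Proof.* Let $q$ cover $R_i$. Let $Q'$ consist of $q$ and the members of $Q$ that cover $R_1,\dots,R_{i-1}$. The update is unchanged until its first access to $R_i$, so $(u,Q')$ is a trap. Its rank gains $2^{U-i}$ and loses at most $\sum_{i<j\le U}2^{U-j}<2^{U-i}$. ∎

**Preparing the traps.** Put $N=\lfloor(n-1)/(U+1)\rfloor$, and give a trap of rank $\rho$ the *weight* $(N+1)^\rho$. Choose a reachable configuration $C$, and a set $\mathcal B$ of at most $N$ process-disjoint traps in $C$, so that the total weight is as large as possible. The maximum exists because the total weights are bounded integers.

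**Lemma 6 (Stability).** Let $B\in\mathcal B$ have rank $\rho$. Let $\alpha$ be an execution from $C$ that involves no process of $B$ or of a higher-ranked trap of $\mathcal B$. Then $\alpha$ swaps no exposed register of $B$.

*Proof.* Let $\mathcal K$ consist of $B$ and the higher-ranked traps. If the claim fails, stop $\alpha$ just before its first swap on an exposed register of any trap in $\mathcal K$. All of $\mathcal K$ is still intact. Use the process about to swap to promote that trap, and discard $\mathcal B\setminus\mathcal K$.

The promotion gains weight at least $(N+1)^{\rho+1}-(N+1)^\rho=N(N+1)^\rho$. The discarded traps weigh at most $(N-1)(N+1)^\rho$. This contradicts maximality. ∎

Some process $p$ belongs to no trap. Run it alone until it is idle. By Lemma 6 this preserves all traps and their ranks, so we may assume that $p$ is idle in $C$. Then $|\mathcal B|=N$, since otherwise we could add $(p,\emptyset)$. Hence $\mathcal B$ contains a set $\mathcal F$ of at least $M=N/2^U$ traps of equal rank.

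From now on, executions start in $C$ and consist of steps of $p$ and firings of distinct members of $\mathcal F$. By Lemma 6, whenever $B\in\mathcal F$ is fired, it leaves the same values in the same set $W(B)$ of at most $U$ registers, and changes no other register.

A scan by $p$ *reports* $B$ if it returns the new value of $B$'s component. The updater of $B$ is idle in $C$, so this happens exactly when $B$'s update is linearized before the scan.

If $A\ne B$, then $W(B)\not\subseteq W(A)$. Otherwise firing $B$ and then $A$ would leave the same memory as firing $A$ alone, yet a subsequent scan must distinguish the two.

The next lemma is a form of the flower lemma of Håstad, Jukna and Pudlák [16].

**Lemma 7 (Core).** Let $t\ge1$, and let $\mathcal G\subseteq\mathcal F$ have more than $t^U$ members. There is a set $K$ of registers, different from $W(B)$ for every $B\in\mathcal G$, with the following property. For each set $T$ of at most $t$ registers, some $B\in\mathcal G$ satisfies
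$$K\subseteq W(B)\qquad\text{and}\qquad W(B)\cap T\subseteq K.$$

*Proof.* Let $d(K)$ count the $B\in\mathcal G$ with $K\subseteq W(B)$. Choose an inclusion-maximal $K$ with $d(K)>t^{U-|K|}$. Such a set exists, because the empty set qualifies and every qualifying set has size at most $U$.

We have $d(K)\ge2$, so $K$ is none of the pairwise incomparable sets $W(B)$. For $R\notin K$, maximality gives $d(K\cup\{R\})\le t^{U-|K|-1}$. Thus $T\setminus K$ meets at most $t^{U-|K|}<d(K)$ of the sets containing $K$. ∎

**Proof of Theorem 1.** Put $t=\lfloor(M/2)^{1/U}\rfloor$, $\ell=t-3U$ and $J=\lfloor M/6\rfloor$. We may assume $\ell,J\ge1$. We construct an execution
$$E\ =\ B_0\ \ (A_1\,\sigma_1\,B_1\,A_1')\ \ (A_2\,\sigma_2\,B_2\,A_2')\ \cdots,$$
where capital letters denote firings and $\sigma_1\sigma_2\cdots$ is a single scan by $p$. The trap $B_0$ is arbitrary. There is no $A_0'$, and we put $W(A_0')=\emptyset$.

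Before block $j\le J$, only $3j-2<M/2$ traps have been used, so more than $t^U$ remain. Apply Lemma 7 to them, obtaining $K_j$. Write $\mathrm{pick}(T)$ for a trap that the lemma supplies for $T$. Block $j$ is built as follows.

1. Fire $A_j=\mathrm{pick}(\emptyset)$.
2. Let $\sigma_j$ be the next $\ell$ steps of the scan, or fewer if it returns.
3. Fire $B_j=\mathrm{pick}(T_j)$. Here $T_j$ consists of the registers accessed in $\sigma_j$ together with $W(B_{j-1})\cup W(A'_{j-1})\cup W(A_j)$, so $|T_j|\le t$.
4. Fire $A'_j=\mathrm{pick}(W(A_j)\cup W(B_j))$.

These three traps are distinct, because each writes a register outside $K_j$.

Suppose the scan returns during $\sigma_k$ for some $k\le J$, and end $E$ after block $k$. For $1\le j\le k$, obtain $E_j$ from $E$ by replacing
$$B_{j-1}\,A'_{j-1}\,A_j\,\sigma_j\,B_j\,A'_j\qquad\text{with}\qquad B_j\,B_{j-1}\,A'_{j-1}\,A_j\,\sigma_j\,A'_j .$$

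Since $A_j$ overwrites $K_j$, the two memories at the start of $\sigma_j$ differ only within $P=W(B_j)\setminus K_j$. The steps of $\sigma_j$ avoid $P$, so they get the same responses in both executions. The firings that $B_j$ has moved past do not write to $P$, and $A'_j$ overwrites $K_j$. The memories therefore agree after $A'_j$. It follows that the scan returns the same vector in $E$ and in every $E_j$.

This vector reports $B_0$, which finished before the scan began. If it reports $B_{j-1}$, it also reports $B_j$, because in $E_j$ the update of $B_j$ finishes before that of $B_{j-1}$ begins. So it reports $B_k$. In $E$, however, $B_k$ is fired after the scan returns. This contradiction proves $S\ge J\ell$.

For $U\le\sqrt{\log n}$ we have $M=\Theta(n/(U2^U))$. Hence $(M/2)^{1/U}=\Theta(n^{1/U})$, which grows faster than $U$. The asymptotic bound follows. ∎

## 5 Implementation

**Shared state.** Fix an integer $h$ with $1\le h\le\lceil\log n\rceil$, and let $b=\lceil n^{1/h}\rceil$. Take the first $n$ leaves of the complete $b$-ary tree of height $h$, together with their ancestors. This tree has $\nu=O(n)$ nodes, and at most $n$ at each depth. We identify its leaves with the processes. The *path* of $u$ runs from leaf $u$ to the root.

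The shared objects are the following.

- A register $X$ holding a name. No name is written twice. *Epoch $z$* is the interval during which $X=z$.
- For each process $u$, a register `Log[u]` holding its sequence of update records, initially empty, and a register `Round[u]`, initially 1.
- For each node $v$, a mailbox `Y[v]`, initially 0, and a register `Sig[v]`, initially $\bot$.
- Registers `Done[r]` for $r\ge0$. All are initially $\bot$ except `Done[0]`.
- A snapshot object $Z$ from (K1), used only by scanners.

A *cut* consists of one prefix of each log. The join $\sqcup$ of two cuts takes the longer prefix in each component. The components of $Z$ are initially empty cuts.

Figure 1 gives the code. The local variables `ru` and `cp` persist between operations, and start as 0 and the empty cut. Each round has its own instance of the procedures `stamp` and `fence`.

```
 1 update(val) {                          // j-th update of process u
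 2   z ← read(X);
 3   for v from leaf u up to the root {
 4     ru ← max(ru, read(Y[u]), read(Y[v]));
 5     if read(Done[ru]) = ⊥ then
 6       { append (val, z, ru, stamp[ru](u)) to Log[u]; return }
 7     Sig[v] := (u, j) }
 8   append (val, z, lost) to Log[u] }

 9 scan() {                               // by process p
10   r0 ← maximum of read(Round[q]) over all q;
11   for r from r0 to r0+2 { Round[p] := r; round(r) }
12   cp ← cp ⊔ read(Done[r0+2]);
13   Z.update(cp); c ← join of Z.scan();
14   return the last (or initial) value of each component of c }

15 round(r) {                             // guarded
16   X := fresh name; last[v] ← ⊥ for all v;
17   repeat { z ← read(X); visit(root); φ ← fence[r](z) }
18   until φ ≠ fail and read(X) = z;
19   for each u: c[u] ← longest prefix of read(Log[u]) with no late record;
20   Done[r] := c }

21 visit(v) {
22   m ← read(Sig[v]);
23   if m ≠ last[v] then {
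24     last[v] ← m; Y[v] := r;
25     Y[author of m] := r;
26     for each child w of v: visit(w) } }
```
**Figure 1.** The common algorithm. Shared writes are denoted by `:=` and local assignments by `←`. An append is a single write.

**Guards.** A process in `round(r)` reads `Done[r]` before each of its other steps, including those in subroutines. It leaves the call as soon as it sees a value other than $\bot$.

Let $t_r$ be the time of the first write to `Done[r]`, with $t_0=0$, and $t_r=\infty$ if there is no such write. No process leaves `round(r)` before $t_r$. By induction over the execution, no process announces or enters round $r$ before $t_{r-1}$. We write $I_r$ for the interval $(t_{r-1},t_r)$.

**Late records.** An update *belongs to round $r$* if it ends in line 6 with `ru` $=r$. It is *lost* if it ends in line 8. In line 19, the $j$-th record of $u$ is *late* if at least one of the following holds.

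- **(a)** It carries the name $z$.
- **(b)** It is lost, and $j$ exceeds the index in `last[u]`, where $\bot$ has index 0.
- **(c)** It belongs to round $r$, has stamp $s$, and $\varphi(u,j,s)$ is true.

**Definition 8 (Fence).** A call `fence[r](z)` returns a predicate or `fail`. It may return `fail` only after reading a name other than $z$ from $X$. A predicate returned during $I_r$ must satisfy two conditions on the updates that belong to round $r$.

- **(F1)** It is false for each update that returned before epoch $z$ began.
- **(F2)** It is true for each update that takes its first step after the call returns and appends its record before $t_r$.

## 6 Correctness

In this section we assume a fence satisfying Definition 8. A write during $I_r$ is *stale* if it is part of a call `round(r')` with $r'<r$.

**Invariant 9 (Rounds).** During $I_r$:

1. All mailboxes and all variables `ru` are at most $r$. The test in line 5 succeeds exactly when `ru` $=r$.
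2. There are at most $n$ stale writes.
3. At most $2n$ epochs begin, and each name read in line 17 of `round(r)` is the name of one of them. Each process performs at most one iteration of that line per name.

*Proof.* No later round has been entered, and all earlier rounds are done. This gives item 1.

The guard of a stale write was read before $t_{r-1}$. The write is therefore its process's first step in $I_r$, which gives item 2.

Each process executes line 16 of round $r$ at most once in $I_r$, and it does so before line 17. Every other write to $X$ is stale. An iteration is repeated only if $X$ has changed. This gives item 3. ∎

A write in line 7 is a *mark* at $v$. Distinct marks at one node have distinct values. A scanner *discovers* a mark when it assigns it to `last[v]`. Within one call of `round`, the variable `last[v]` only moves forward through the marks at $v$.

**Lemma 10 (Propagation).** Suppose a call `visit(v)` begins after an update $o$ of process $u$ has marked $v$. Let $w$ be $v$ or a node below $v$ on the path of $u$. When the call returns, `last[w]` is the mark of $o$ at $w$ or a later one.

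*Proof.* For $w=v$ this follows from line 22. Suppose it holds for an inner node $w$, and let $w'$ be the child of $w$ on the path. The scanner discovered its present value of `last[w]` after $o$ marked $w$, and hence after $o$ marked $w'$. It then called `visit(w')`, and that call has finished. So the claim holds for $w'$. ∎

**Linearizability.** A cut is *valid at time $\tau$* if it contains every update that returned before $\tau$, and no update invoked after $\tau$. If two cuts are valid at $\tau$ and $\tau'$ respectively, their join is valid at $\max(\tau,\tau')$.

**Lemma 11 (Valid cuts).** Every cut written to `Done[r]` is valid at some time in $I_r$.

*Proof.* The writer passed the guard of line 20, so lines 16–19 ran within $I_r$. Let $z$ be the name in its last iteration, and let $\tau\in I_r$ be the start of epoch $z$.

Consider an update that returned before $\tau$. Its record is read in line 19. Condition (a) fails because $z$ was fresh, (b) fails by Lemma 10, and (c) fails by (F1). The same holds for all earlier records of that process, so the update is in the cut.

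Now consider an update invoked after $\tau$ whose record is read in line 19. All its steps lie in $I_r$. If it read $z$, then (a) holds. Otherwise its first step came after epoch $z$ ended, and so after the successful test in line 18. If it is lost, its index exceeds the one in `last[u]`, and (b) holds. If it is not lost, it belongs to round $r$ by Invariant 9.1, and (c) holds by (F2). In each case it is excluded from the cut. ∎

**Proposition 12.** The algorithm of Figure 1 is linearizable.

*Proof.* The registers `Round[q]` never decrease. When a scan is invoked, nobody has therefore entered round $r_0+1$. So $I_{r_0+2}$ lies within the scan, and the cut read in line 12 is valid at a time during the scan. Every other cut joined in line 13 is valid at some time before the scan ends. Hence the resulting join is also valid at a time during the scan.

Order the completed scans $s_1,s_2,\dots$ by the linearization of their calls to `Z.scan`. The components of $Z$ only grow, so the resulting cuts form a chain $c^1\subseteq c^2\subseteq\cdots$. Let $c^0$ be empty. Place the updates of $c^i\setminus c^{i-1}$ just before $s_i$, in order of invocation. Place any remaining completed updates at the end, also in order of invocation. This sequence is legal.

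It also respects real time. For two scans, this follows from the linearizability of $Z$. For a scan and an update, it follows from the validity of the scan's cut. Finally, suppose update $o$ returns before update $o'$ is invoked. Every valid cut containing $o'$ contains $o$, so $o$ is placed first. ∎

**The cost of visits.** A single update can mark $h+1$ nodes, which suggests $\Theta(nh)$ discoveries per round. Checking two mailboxes in line 4 removes the factor $h$.

**Lemma 13 (Discoveries).** A process $p$ in `round(r)` makes $O(n)$ discoveries during $I_r$.

*Proof.* We consider only discoveries by $p$ in $I_r$. A *pass* is a call `visit(root)` by $p$. The *window* of a mark runs from the first read in its iteration of line 4 to the mark itself.

At most $\nu+n$ discovered marks have windows that start before $I_r$: those stored at time $t_{r-1}$, and one in progress per process. Call the other discovered marks *current*. By Invariant 9.1, both mailbox reads in the window of a current mark returned less than $r$.

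A mark at $v$ is *overtaken* if $p$ performs the write in line 24 of `visit(v)` within the mark's window.

*Marks that are not overtaken.* List all discoveries at $v$ as $m_1,m_2,\dots$. For $i\ge3$, the mark $m_i$ was written after $p$ read $m_{i-1}$. It was therefore written after $p$ set `Y[v]` to $r$ on discovering $m_{i-2}$.

If $m_i$ is current and not overtaken, its entire window follows that write. A stale write to `Y[v]` must then lie between the discoveries of $m_{i-2}$ and $m_i$. Each stale write lies in at most two such intervals. Over all nodes, at most $2\nu+2n$ current marks are not overtaken.

*Overtaken marks.* Fix a process $u$. List its current overtaken marks as $m_1,m_2,\dots$, in order of writing, and assign to each a pass that overtakes it. The assigned passes are nondecreasing. We need three observations.

1. *If an update of $u$ has a current mark, and a later update of $u$ makes a mark in $I_r$, then the first update marks the whole path.* Otherwise it stopped in line 6 with `ru` $=r$, after which $u$ makes no further mark in $I_r$.

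2. *At most two listed marks are assigned to one pass.* A pass descends the path of $u$ and an update ascends it, so marks assigned to the same pass belong to different updates. Suppose there were three. The first is written after the pass reads its node. By observation 1, the middle update overwrites it, and does so before the pass overtakes the third. The first mark is then never discovered, a contradiction.

3. *If $m_{i+1}$ is assigned to pass $\pi$, then $m_i$ is discovered by the end of pass $\pi+1$.* If the two marks belong to the same update, apply Lemma 10 to the visit that pass $\pi$ makes to the child, on the path of $u$, of the node of $m_{i+1}$. Otherwise, by observation 1, the update of $m_i$ marked the root before pass $\pi+1$ began. Lemma 10 then applies to that pass.

Suppose $m_{i+6}$ exists, and let $\pi$ be the pass of $m_{i+1}$. By observation 2, the pass of $m_{i+5}$ is at least $\pi+2$. By observation 3, $p$ discovers $m_i$ and sets `Y[u]` to $r$ in line 25 before the window of $m_{i+6}$ begins. So a stale write to `Y[u]` lies between the marks $m_i$ and $m_{i+6}$.

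If `Y[u]` receives $s_u$ stale writes, the list therefore has at most $6(s_u+1)$ members. Summing over $u$ gives at most $12n$. ∎

Each discovery costs $O(b)$ steps, and there are at most $2n$ passes. Guards double the number of steps, and a call `round(r)` takes $O(1)$ steps after $t_r$. A scan makes three such calls. This proves the following bounds.

**Proposition 14.** Suppose `stamp` takes at most $U_f$ steps, and each process takes at most $S_f$ steps in calls of `fence[r]` during $I_r$. Then $U=O(h+U_f)$ and $S=O(nb+S_f)$.

## 7 Two fences

Fix a round $r$. Apart from $X$ and the logs, all variables in this section are private to that round. We consider only events in $I_r$.

### 7.1 Logarithmic updates

This fence uses bits `T[1]`, `T[2]`, …, initially 0, and a register `Tick[z]` for each name, initially $\bot$. Each scanner keeps a local index `k`, initially 1, between calls.

```
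27 fence(z) {
28   while read(T[k]) = 1: k ← k+1;
29   e ← read(Tick[z]);
30   if e = ⊥ then { e ← k; Tick[z] := e }
31   T[e] := 1; return the predicate "stamp ≥ e" }

32 stamp(u) { binary-search T[1..2n] for its last 1;
              return that index, or 0 if there is none }
```
**Figure 2.** The fence for Theorem 3.

**Proof of Theorem 3.** A bit is set only after some process has seen all earlier bits set. The set bits therefore form a prefix.

Let $a$ be the length of this prefix when `Tick[z]` is first written. Every process that writes some $e$ to `Tick[z]` read `T[e]` $=0$ before that moment, so $e\le a+1$. Thus the calls for one name extend the prefix by at most one bit in total. By Invariant 9.3, its length is at most $2n$.

The binary search ends at an index whose bit it read as 1 and whose successor it read as 0, with sentinels at 0 and $2n+1$. Its result therefore lies between the prefix lengths at its start and at its end.

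The bit `T[e]` of line 31 was read as 0 by a process that had already read $z$ from $X$. This gives (F1). The bit is 1 when the call returns, which gives (F2).

We have $U_f=O(\log n)$. The index `k` never decreases and a process makes at most $2n$ calls, so $S_f=O(n)$. Apply Propositions 12 and 14 with $h=\lceil\log n\rceil$ and $b=2$. ∎

### 7.2 Constant updates

Here scanners write $z$ into a second tree, at nodes that meet every path. If an older write may be pending at a node, they move to its children. At a leaf, they read the length of the log instead.

With $k$ scanners, at most $k$ nodes can be obstructed. An epoch then creates $O(kb)$ nodes of work, which the scanners share. One scanner might still be left with most of that work, so a scanner that has done enough moves to a new *stage*, with a fresh tree. Few scanners can do this much work, so the new stage has fewer possible obstructions.

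**State of a stage.** Stage $i$ has a register `H[i,v]`, initially $\bot$, for each inner node $v$. It also has a *board*, which is a snapshot object from (K2). A process *posts* an entry by appending it to its own component of the board. Scanning the board gives a *view*, and the views of a board form a chain under inclusion.

An entry `claim(z,v)` is *pending* while it is the last entry of its process. For a name $z$ and a view $V$, we use two further terms.

- The root is *needed*. The children of a needed node $v$ are needed if $V$ contains `split(z,v)` but not `sealed(z,v)`.
- A needed node $v$ is *open* if $V$ has no `split`, `sealed` or `polled` entry for $(z,v)$.

Each process $p$ has a fixed order $\pi_p$ on the nodes, with shallower nodes first. Given a sequence $\sigma$ of distinct nodes, call a member $v$ a *peak* for $p$ if every member preceding $v$ in $\pi_p$ also precedes $v$ in $\sigma$. We choose the orders by the following variant of the contention bound of Anderson and Woll [3], proved in Appendix A.

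**Lemma 15 (Orders).** The orders can be chosen so that, for every set of $k\ge1$ processes and every sequence of $m\ge1$ distinct nodes of equal depth, these processes have at most $5(k+m)\log n$ peaks in total.

Put $\Lambda=20n(h+1)b^2\lceil\log n\rceil$. In Figure 3, the local variables `i` and `work` start at 0 and persist between calls. Posts go to the board of stage `i`.

```
33 fence(z) {                             // by process p
34   if work ≥ Λ then { i ← i+1; work ← 0 }
35   loop {
36     V ← Board[i].scan();
37     if read(X) ≠ z then return fail;
38     if no node is open for z in V then return φ[i,z,V];
39     v ← first open node in π_p; work ← work+1;
40     if v is a leaf then post polled(z, v, length of read(Log[v]))
41     else if V has a pending claim(z', v) with z' ≠ z then post split(z, v)
42     else { post claim(z, v);
43            if read(X) ≠ z then { post cancel; return fail }
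44            H[i,v] := z; post sealed(z, v) } } }

45 stamp(u) { return read(H[i,v]) for all 0 ≤ i ≤ h
              and all inner nodes v on the path of u }
```
**Figure 3.** The fence for Theorem 2.

The predicate returned in line 38 holds for $(u,j,s)$ in either of two cases:

- the stage-$i$ part of $s$ contains $z$, or contains a name that does not occur in $V$;
- $V$ contains `polled(z,u,ℓ)` with $j>\ell$.

The value $\bot$ is not a name. We call an execution of line 39 a *task*. By line 37, every view used in line 38 or 39 was taken during epoch $z$.

**Lemma 16 (Work).** If $k$ processes enter a stage, they perform at most $k\Lambda/b$ tasks in it. No process enters stage $h+1$.

*Proof.* Assume $k\ge1$, and fix a name $z$. Each process has at most one claim for an older name that is pending during epoch $z$. Indeed, any subsequent claim is preceded by a read in line 37 that takes place after epoch $z$ began. Hence at most $k$ nodes are split for $z$, and at most $kb$ nodes are needed at any one depth.

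Fix a depth $d$, and consider the chain of views in which a task for $z$ selects a node of depth $d$. In each of these views, no shallower node is open.

The set of needed nodes of depth at most $d$ can only shrink along this chain. To see this, use induction on depth, and take a non-root node that is needed in a later view. Its parent is needed and unsealed in that view, and hence also in an earlier one. The parent was not open in the earlier view, so it was already split. The node was therefore needed in the earlier view too.

It follows that the open nodes of depth $d$ also form a decreasing chain of sets. Let $\sigma$ list the first of these sets, ordered by the last view in which each node is open, with ties broken arbitrarily.

Suppose $p$ selects $v$. Every member of $\sigma$ that precedes $v$ in $\pi_p$ has already ceased to be open, so $v$ is a peak for $p$. Moreover, $p$ selects $v$ at most once for $z$, since it then either posts a result for $v$ or abandons $z$. By Lemma 15, there are at most $10kb\log n$ tasks for this name and depth.

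There are at most $2n$ names and $h+1$ depths, which gives the first claim. A process leaves a stage only after $\Lambda$ tasks, so at most $k/b$ processes enter the next one. Since $n\le b^h$, none enters stage $h+1$. ∎

**Lemma 17.** Figure 3 satisfies Definition 8.

*Proof.* The call fails only after seeing $X\ne z$. Suppose it returns a predicate with view $V$ in stage $i$. By Lemma 16 we have $i\le h$, so `stamp` reads this stage. Let $\tau$ be the start of epoch $z$.

For (F1), consider the $j$-th update of $u$, and suppose it returned before $\tau$. Every name it read in stage $i$ had been posted in a claim before $\tau$. Such a name occurs in $V$ and differs from $z$. Every poll of $u$ for $z$ took place after $\tau$, and found a log of length at least $j$. The predicate is therefore false.

For (F2), no node is open in $V$. So the path of $u$ contains either a polled leaf or a sealed inner node $v$. In the first case, any update starting after the call has an index larger than the polled length.

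In the second case, some process $q$ wrote $z$ to `H[i,v]` before $V$ was taken. We claim that no older name is written there afterwards. A process writing an older name $z'$ passed line 43 before $\tau$. Its claim was thus pending from before $\tau$ until its write. If that write came after the write of $q$, the view used by $q$ would have shown the pending claim, and $q$ would have split $v$ instead.

Consequently, an update starting after the call reads either $z$ or a newer name at $v$. Newer names do not occur in $V$, which was taken during epoch $z$. The predicate is therefore true. ∎

**Proof of Theorem 2.** A single call performs at most $\nu$ tasks. Hence a process performs at most $\Lambda+\nu$ tasks per stage, and posts at most two entries per task. Each board receives $n^{O(1)}$ updates, so its operations take $O(\log^3 n)$ steps by (K2). Each call also has at most one loop iteration that is not a task.

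By Lemma 16 there are at most $h+1$ stages. Thus
$$U_f=O(h^2),\qquad S_f=O(h\Lambda\log^3 n)=O\big(h^2\,n^{1+2/h}\log^4 n\big).$$
Apply Lemma 17 and Propositions 12 and 14 with $h=\lceil3/\varepsilon\rceil$. If this exceeds $\lceil\log n\rceil$, Theorem 3 already gives the claim. ∎

## 8 Discussion

**The scanner lock, revisited.** Lemma 6 stalls a process just before a write that would disturb a trap, and the argument continues with a different scanner. A scanner lock forbids this. The lock assumed in [12] therefore matters for complexity as well as for the proof: no wait-free read/write algorithm can drop it and keep both of Jayanti's bounds.

**Stronger primitives.** Suppose $X$ supports fetch-and-increment. A scanner can increment it, read the logs, and keep the records that carry a smaller value than the one it produced. This cut is valid at the time of the increment. Joining such cuts through $Z$, as in Proposition 12, gives $U=O(1)$ and $S=O(n)$. Theorem 1 thus separates fetch-and-increment from swap for this problem, although both have consensus number two.

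**What remains open.** Two quadratic gaps remain. For linear scans, the optimal update time lies between $\Omega(\sqrt{\log n})$ and $O(\log n)$. For $O(n^{1+\varepsilon})$-step scans, it lies between $1/\varepsilon$ and $O(1/\varepsilon^2)$.

Our algorithms use unboundedly many registers of unbounded size, and we have not tried to recycle them. The orders in Lemma 15 are obtained by a probabilistic argument, although the resulting algorithm is deterministic.

## 9 Related work

**Snapshots with fast updates.** Constant-time updates with one scanner were obtained by Kirousis, Spirakis and Tsigas [23], by Riany, Shavit and Touitou [25], by Jayanti [21], and by Fatourou and Kallimanis [14]. The last three papers handle multiple scanners with stronger primitives. Tagging updates with a value published by a scanner comes from this line of work, and our rounds resemble Jayanti's virtual scans. Giakkoupis, Helmi, Higham and Woelfel [15] obtain constant-time updates from registers, with obstruction-free scans.

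The polylogarithmic algorithms of [5, 6, 10] also have fast scans, in the limited-use, expected and amortized senses respectively. They do not give sublinear deterministic worst-case updates in unbounded executions. We use [5] only within a round, where the number of operations is polynomial.

Making cuts comparable is an instance of lattice agreement [9]. The bit array of Section 7.1 acts as a bounded max register [4]. The division of work in Section 7.2 follows Anderson and Woll [3].

**Lower bounds.** Israeli and Shirazi [20] prove a linear bound for updates from single-writer registers. Attiya, Ellen and Fatourou [8] extend it to partitioned implementations, where each base object is modified only by updates to one component. Theorems 2 and 3 show that these bounds do not extend to general register implementations.

Ellen, Fatourou and Ruppert [13] prove superlinear scan bounds for space-optimal multi-writer snapshots. The trade-off of Hendler and Khait [17] has the form $U=\Omega(\log(n/S))$, which gives nothing once $S\ge n$. Sulimany, Cory and Petrank [26] study a different cost, the visibility of reads in adaptive snapshots. We know of no earlier superlinear scan bound for implementations with arbitrarily many multi-writer registers.

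Our proof builds on the covering arguments of Burns and Lynch [11] and of Jayanti, Tan and Toueg [22]. Ordering patterns of covered positions lexicographically appears in [7], and keeping a scan from returning by hiding updates appears in [13, 20]. The new step is to maximize a weight over many traps at once. This yields a large family whose members can be fired in any order without affecting one another.

**Verification.** Delbianco et al. [12] represent the logical order of updates as auxiliary state that the scanner rearranges. Öhman and Nanevski [24] verify Jayanti's further algorithms, including the multi-scanner one, using visibility relations. Our scanners also decide the order of updates after the fact, but our proofs are not mechanized.

## 10 Conclusions

With only reads and writes, concurrent scanners make Jayanti's optimal bounds impossible. Constant-time updates force a scan exponent strictly above one, and every such exponent is achievable. Linear scans force the update time to grow with $n$, and logarithmic growth suffices.

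## A Choosing the orders

*Proof of Lemma 15.* For each process and each depth, independently, order the nodes of that depth uniformly at random. Fix a set of $k$ processes and a sequence of $m\le n$ nodes of equal depth.

The number $x_p$ of peaks for $p$ is distributed as the number of left-to-right maxima of a uniform permutation of $m$ elements. This is a sum of independent indicators with means $1,1/2,\dots,1/m$. Hence
$$\mathbb E\,[2^{x_p}]=\prod_{i=1}^m(1+1/i)=m+1\le n^2 .$$
By independence and Markov's inequality,
$$\Pr\Big[\sum_p x_p>5(k+m)\log n\Big]\le n^{2k-5(k+m)}.$$

At a given depth there are at most $n^{k+m}$ choices of processes and sequence. The probability that any of them violates the bound is therefore at most
$$\sum_{k,m\ge1}n^{-2k-4m}<1 .$$
So suitable orders exist at each depth. Concatenating them by increasing depth gives the orders $\pi_p$. ∎
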